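\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\tHB}{\tau^{\rm HB}}
\newcommand{\tSW}{\tau^{\rm SW}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Int}{Int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Torpid Mixing for the Potts Model\\ without the Large-$q$ Assumption}
\author{Claude}
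\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider heat bath dynamics and the Swendsen-Wang algorithm for the
$q$-state Potts model on a torus of side $L$ in dimension $d\ge3$. For $q$
large depending on $d$, Borgs, Chayes and Tetali proved that both mixing
times are exponential in $L^{d-1}$ at the transition point, and that heat
bath dynamics is equally slow at all lower temperatures. We prove the heat
bath bound for every $q\ge2$ and every temperature below the transition. At
a discontinuous transition, we prove both bounds unless every magnetization
between zero and the spontaneous one is realized by an ergodic Gibbs state.
We show that the transition is discontinuous, and that this alternative does
not occur, for all $q\ge3$ once $d$ exceeds an absolute constant. Hence
Swendsen-Wang is torpid for all but finitely many pairs $(d,q)$ with
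$q\ge3$. As a by-product, the slab threshold of the random cluster model
equals its critical point for every integer $q\geq 2$.
\end{abstract}

\section{Introduction}

When several phases of a lattice spin system coexist, a Markov chain that
cannot jump between them has to build an interface in order to mix. In a
periodic box of side $L$ in $\bbZ^d$, this should take a time exponential in
$L^{d-1}$. For the Potts model, the prediction applies to heat bath (HB)
dynamics at all inverse temperatures above the transition point $\beta_0$.
It applies to both HB and the Swendsen-Wang (SW) algorithm at $\beta_0$, if
the transition is discontinuous.

Following work on the complete graph \cite{GJ} and weaker bounds on the
lattice \cite{Seven}, Borgs, Chayes and Tetali \cite{BCT} confirmed both
predictions for $q\ge q_0(d)$, with matching upper bounds for all $q$. Their
lower bounds rest on Pirogov-Sinai theory, in which $1/q$ is the small
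parameter. The restriction on $q$ has since been removed in two cases. For
$d=2$, Gheissari and Lubetzky \cite{GL} proved the HB bound for all
$\beta>\beta_0$, and both bounds at $\beta_0$ whenever the transition is
discontinuous, which it is for $q>4$ \cite{DGHMT}. For $q=2$, the HB bound
follows from Pisztora's coarse graining \cite{Pis} and Bodineau's slab
theorem \cite{Bod}, which relies on the positivity of the Ising surface
tension \cite{LP}. In the other direction, Blanca, Gheissari, Park and Zhang
\cite{BGPZ} recently proved that HB mixes in polynomial time for all $q$,
$d$ and $\beta<\beta_0$.

This paper treats $d\ge3$ and general $q$, where there is neither a small
parameter nor planar duality. We use Gaussian domination \cite{FSS} and the
chessboard estimate \cite{FILS} instead. Gaussian domination alone charges
an interface only a cost of order $L^{d-2}$. Our main observation is that
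this cost diverges when $d\ge3$, and that this suffices to start a Peierls
argument whenever the magnetizations of the pure phases form a disconnected
set.

We now fix notation. Let $q\ge2$ be an integer, $[q]=\{1,\dots,q\}$ and
$T_{L,d}=(\bbZ/L\bbZ)^d$. For $\sigma\in[q]^{T_{L,d}}$, let $E(\sigma)$ be
the set of edges whose endpoints have the same color. The Potts measure at
inverse temperature $\beta>0$ is
\[
\mu_L(\sigma)=Z_L^{-1}e^{\beta|E(\sigma)|}.
\]
A \emph{state} is a translation-invariant Gibbs measure of this model on
$\bbZ^d$. The \emph{magnetization} of an ergodic state $\mu$ is
\[
\theta(\mu)=\frac{q\max_{\alpha\in[q]}\mu(\sigma_0=\alpha)-1}{q-1},
\]
and $\Theta(\beta)$ denotes the set of magnetizations of all ergodic states.
Its largest element is the magnetization $\theta^1(\beta)$ of the state with
monochromatic boundary conditions. The transition point is
$\beta_0=\inf\{\beta:\theta^1(\beta)>0\}\in(0,\infty)$, and the transition
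is \emph{discontinuous} if $\theta^1(\beta_0)>0$.

The mixing time of a chain is the first time at which, from every starting
point, its total variation distance from equilibrium is at most $1/(2e)$. We
write $\tHB(T_{L,d})$ and $\tSW(T_{L,d})$ for the mixing times of the two
chains, which are defined in Section~\ref{sec:alg}. By
\cite[Theorem 1.1]{BCT}, both are $e^{O(L^{d-1})}$ for fixed $d,q,\beta$.

\begin{theorem}\label{thm:HB}
Let $d\ge3$, $q\ge2$ and $\beta>\beta_0$. There is $c=c(d,q,\beta)>0$ such
that, for all sufficiently large $L$,
\[
\tHB(T_{L,d})\ge e^{cL^{d-1}}.
\]
\end{theorem}

Together with \cite{GL} and \cite{BGPZ}, this decides between polynomial
mixing and mixing time $e^{\Theta(L^{d-1})}$ for HB at every
$\beta\ne\beta_0$, for all $q\geq2$ and $d\ge2$.

\begin{theorem}\label{thm:SW}
Let $d\ge3$, $q\ge2$ and $\beta=\beta_0$. Suppose that $\Theta(\beta_0)$ is
not the whole interval $[0,\theta^1(\beta_0)]$. Then there is $c=c(d,q)>0$
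such that, for all sufficiently large $L$,
\[
\tSW(T_{L,d})\ge e^{cL^{d-1}}\qquad\text{and}\qquad
\tHB(T_{L,d})\ge e^{cL^{d-1}}.
\]
\end{theorem}

The hypothesis holds at every discontinuous transition with at most
countably many ergodic states. (The expected number is $q+1$.) We verify it
in high dimensions, uniformly in $q$.

\begin{theorem}\label{thm:highd}
There are absolute constants $d_0<\infty$ and $\eps>0$ such that, for all
$d\ge d_0$ and all $q\ge3$, we have $\theta^1(\beta_0)>\eps$ and
$\Theta(\beta_0)\cap(0,\eps]=\emptyset$.
\end{theorem}

Discontinuity was known for $q\ge q_0(d)$ \cite{KS}. The closest result to
Theorem~\ref{thm:highd} is due to Biskup and Chayes \cite{BC}, who proved
that the magnetization has a jump when $q\ge3$ and $d\ge d_0(q)$. Their
threshold depends on $q$, and they do not show that the jump occurs at
$\beta_0$. Applying the theorems above for $d\ge d_0$, and \cite{BCT} in
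each of the finitely many other dimensions, we obtain the following.

\begin{corollary}\label{cor:main}
For all but finitely many pairs $(d,q)$ with $d\ge2$ and $q\ge3$, the
quantity $\log\tSW(T_{L,d})$ is of order $L^{d-1}$ at $\beta=\beta_0$, and
$\log\tHB(T_{L,d})$ is of order $L^{d-1}$ at every $\beta\ge\beta_0$.
\end{corollary}

The condition $q\ge3$ is needed, since SW mixes in polynomial time for $q=2$
\cite{GuoJ}. One would like Theorem~\ref{thm:SW} to assume only that the
transition is discontinuous, and we do not achieve this. For the finitely
many pairs with $3\le d<d_0$ and $3\le q<q_0(d)$, we neither prove
discontinuity nor exclude a full interval of magnetizations. Also, unlike
the exponent in \cite{BCT}, our constants $c$ are not explicit.

The estimate behind Theorem~\ref{thm:HB} has a consequence in equilibrium.
Let $p_c=1-e^{-\beta_0}$. The \emph{slab threshold} $\hat p_c$ is the
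infimum of those $p$ for which, for some $h$, the free random cluster
measure on $\{-h,\dots,h\}^{d-2}\times\{-N,\dots,N\}^2$ connects $0$ to $x$
with probability bounded below uniformly in $N$ and $x$.

\begin{theorem}\label{thm:slab}
For all $d\ge3$ and all integers $q\ge2$, we have $\hat p_c=p_c$.
\end{theorem}

This equality was conjectured in \cite{Pis}, and was known for $q=1$
\cite{GM} and $q=2$ \cite{Bod}. A weaker statement for integer $q$ was
derived from the infrared bound in \cite{DT}. Our proof uses a criterion of
Severo \cite{Sev}.

Section~\ref{sec:prelim} collects definitions and known tools and outlines
the argument. Section~\ref{sec:states} describes the ergodic states.
Section~\ref{sec:key} proves the two key estimates, using a form of the
chessboard estimate established in the appendix. Theorems~\ref{thm:HB} and
\ref{thm:SW} are proved in Section~\ref{sec:lower},
Theorem~\ref{thm:highd} in Section~\ref{sec:highd}, and
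Theorem~\ref{thm:slab} in Section~\ref{sec:slab}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Algorithms and the Random Cluster Model}\label{sec:alg}

A step of HB picks a uniform vertex and resamples its color from $\mu_L$
conditioned on all other colors. A step $\sigma\to\sigma'$ of SW \cite{SW}
has two parts. First, each edge of $E(\sigma)$ is declared open
independently with probability $p=1-e^{-\beta}$, which gives an edge
configuration $\omega$. Second, each cluster of $\omega$ receives an
independent uniform color. If $\sigma$ has law $\mu_L$, then both
$(\sigma,\omega)$ and $(\sigma',\omega)$ have the Edwards-Sokal law $\pi_L$
\cite{ES}, and $\omega$ has the random cluster law
\[
\phi_L(\omega)\propto\Bigl(\frac p{1-p}\Bigr)^{|\omega|}
q^{\#\text{clusters}(\omega)}.
\]
For a state $\mu$, let $\pi_\mu$ be the law of $(\sigma,\omega)$ when
$\sigma$ is drawn from $\mu$ and edges are opened in the same way. It is
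ergodic if $\mu$ is, being a factor of the product of $\mu$ with an i.i.d.\
field. The ergodic components of a state are states
\cite[Chapter 14]{Geo}.

Let $\Lambda_r=\{-r,\dots,r\}^d$. We write $\phi^\xi_B$ for the random
cluster measure in a box $B$ with boundary condition $\xi$, and
$\phi^0,\phi^1$ for the free and wired measures on $\bbZ^d$. We use the FKG
inequality, the domain Markov property, monotonicity in $p$ and $\xi$, and
the following facts, all found in \cite[Chapters 3--5]{Gri}. Given the other
edges, an edge is open with probability $p$ if its endpoints are otherwise
connected, and with probability $p_-=p/(p+q(1-p))$ if not. The function
$\theta^1(\beta)$ equals $\phi^1(0\lra\infty)$ and is right-continuous.
Finally,
\begin{equation}\label{theta0}
\theta^0(\beta):=\phi^0(0\lra\infty)>0\qquad\text{for }\beta>\beta_0 .
\end{equation}

\subsection{Mixing Time and Conductance}

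Let $\sigma\to\sigma'$ be one step of either chain in equilibrium, and let
$0<\mu_L(S)\le1/2$. Started from $\mu_L(\cdot\mid S)$, the chain is outside
$S$ at time $t$ with probability at most
$t\,\bbP(\sigma\in S,\sigma'\notin S)/\mu_L(S)$. At the mixing time $\tau$
this probability exceeds $1/4$. Hence
\begin{equation}\label{cond}
\tau\ge\frac{\mu_L(S)}{4\,\bbP(\sigma\in S,\ \sigma'\notin S)}.
\end{equation}

\subsection{Gaussian Domination}

Let $u_1,\dots,u_q$ be the standard basis of $\bbR^q$, and put
$s_x=u_{\sigma_x}$. For a finite set $A$ of vertices,
$m_A=|A|^{-1}\sum_{x\in A}s_x$ is the vector of color frequencies in $A$. On
$\bbR^q$, both $|\cdot|$ and $\dist$ refer to the maximum norm.

Orient each edge $e=xy$ and set $\nabla_es=s_y-s_x$. Then $\mu_L(\sigma)$ is
proportional to $\exp(-\frac\beta2\sum_e\|\nabla_es\|_2^2)$. The Gaussian
domination bound of Fr\"ohlich, Simon and Spencer \cite{FSS} (see also
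\cite{Bis}) states that, for even $L$ and arbitrary vectors $g_e\in\bbR^q$,
\begin{equation}\label{GD}
\mu_L\Bigl(\exp\sum_eg_e\cdot\nabla_es\Bigr)\le
\exp\Bigl(\frac{\|g\|^2}{2\beta}\Bigr),
\qquad \|g\|^2=\sum_e\|g_e\|_2^2 .
\end{equation}
This is often stated only when $g$ is a gradient. The general case follows
by projecting $g$ orthogonally onto the gradients.

\subsection{Proof Strategy}

Let $\rho(\mu)=\mu(s_0)$, and let $\cM=\cM(\beta)\subset\bbR^q$ be the set
of vectors $\rho(\mu)$ with $\mu$ an ergodic state. We show that $\cM$ is a
closed subset of a star with $q$ arms, one for each color. For
$\beta>\beta_0$ it misses the center, and so is disconnected.

Cut the torus into blocks of a large fixed side $k$. On a smaller fixed
scale, color frequencies are close to $\cM$ except at a cost of volume
order. By \eqref{GD}, passing from that scale to scale $k$ changes them very
little, except at a cost per block that grows with $k$. The chessboard
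estimate turns this into a Peierls bound for blocks whose frequencies are
far from $\cM$. If $\cM$ has two separated parts, contours between them
therefore have a cost proportional to their area.

At $\beta_0$ there is a further difficulty. No symmetry relates the two
sides of the bottleneck, and we know only that each has probability at least
$e^{-CL^{d-1}}$. We therefore prove the Peierls bound for a measure tilted
in favor of the lighter side. We then place the bottleneck at droplets of a
small volume fraction $v$. The tilt changes their weight by
$e^{O(vL^{d-1})}$, which is dominated by their surface cost.

\section{Translation-Invariant States}\label{sec:states}

From now on $d\ge3$. We first move information between the torus and the
states, in both directions. For another way of constraining all states by
estimates on the torus, see \cite{BKo}.

\begin{lemma}\label{lem:transfer}
(i) Identify the vertices of $T_{L,d}$ with the box $\{0,\dots,L-1\}^d$. If
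$\mu$ is a state and the event $\cA$ depends only on the spins and edges of
this box, then $\pi_\mu(\cA)\le e^{3d\beta L^{d-1}}\pi_L(\cA)$.

(ii) Let $\pi'_L$ be probability measures with
$\pi'_L\le e^{o(L^d)}\pi_L$ along a sequence $L\to\infty$. Average $\pi'_L$
over the translations of the torus. Then every local limit point of these
averages is $\pi_\mu$ for some state $\mu$.
\end{lemma}

\begin{proof}
(i) Any boundary condition adds at most $2dL^{d-1}$ edges to the box, and
the periodic one adds $dL^{d-1}$. Compare both measures with the free one.

(ii) Fix a finite box $\Lambda$ and a local function $F$, and let $Y=F-F'$,
with $F'$ defined in one of two ways. Either $F$ depends only on the spins
and $F'$ is its conditional expectation given the spins outside $\Lambda$,
or $F$ is arbitrary and $F'$ is its conditional expectation given all spins
and the edges outside $\Lambda$. In both cases $Y$ is a bounded local
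function that does not depend on $L$. Under $\pi_L$, well separated
translates of $Y$ are conditionally independent and centered.

Split all translates into a bounded number of well separated families, up to
a remainder of size $O(L^{d-1})$. By Hoeffding's inequality, for each
$t>0$ the average of all translates exceeds $t$ in absolute value with
$\pi_L$-probability at most $e^{-c(t)L^d}$ for large $L$. Thus $Y$ has mean
zero under every limit point. The first choice of $F'$ gives the DLR
equations, and the second gives the conditional law of $\omega$.
\end{proof}

Let $Y$ be a function of the spins and edges in a fixed box $B$. Let
$Y_1,\dots,Y_N$ be its translates to $N\ge cL^d$ disjoint copies of $B$ in
$\{0,\dots,L-1\}^d$. Jensen's inequality and Lemma~\ref{lem:transfer}(i)
give, for every state $\mu$,
\begin{equation}\label{transfer}
\pi_\mu(Y)\le\liminf_{L\to\infty,\ L\text{ even}}\
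\frac1N\log\pi_L\bigl(e^{Y_1+\dots+Y_N}\bigr).
\end{equation}

\begin{lemma}\label{lem:star}
Let $\mu$ be an ergodic state and $\theta=\theta(\mu)$. Then
$\theta=\pi_\mu(0\lra\infty)\in[\theta^0(\beta),\theta^1(\beta)]$, and for
some color $\alpha$,
\begin{equation}\label{star}
\rho(\mu)=\frac{1-\theta}q\,(1,\dots,1)+\theta u_\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $Y$ depends only on the edges of $B$. Apply \eqref{transfer} to
$\lambda Y$ and use the domain Markov property of $\phi_L$. This gives
$\lambda\pi_\mu(Y)\le\log\max_\xi\phi^\xi_B(e^{\lambda Y})$, and letting
$\lambda\downarrow0$,
\begin{equation}\label{maxxi}
\pi_\mu(Y)\le\max_\xi\phi_B^\xi(Y).
\end{equation}
Take $Y=\one_\cA(p_--\omega_e)$ and $Y=\one_\cA(\omega_e-p)$, where $\cA$ is
a local edge event not involving $e$. It follows that, given all other
edges, $e$ is open with $\pi_\mu$-probability in $[p_-,p]$. By the
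Burton-Keane theorem \cite{BuK}, a translation-invariant measure with this
finite energy property has at most one infinite cluster. By ergodicity the
color $\alpha$ of that cluster, if it exists, is deterministic.

For a finite set $A\ni0$, the probability that the cluster of $0$ is $A$ and
has a given color does not depend on that color. This follows from the DLR
equation in $A$, since a closed edge has weight $e^\beta(1-p)=1$ when it is
monochromatic, and weight $1$ otherwise. Hence \eqref{star} holds with
$\pi_\mu(0\lra\infty)$ in place of $\theta$, and so the two are equal.

Finally, apply \eqref{maxxi} to $Y=\pm\one\{0\lra\partial\Lambda_r\}$ and
$B=\Lambda_R$. Letting $R\to\infty$ and then $r\to\infty$ gives
$\theta^0\le\theta\le\theta^1$.
\end{proof}

Next we show that Gaussian domination holds in every ergodic state, whether
or not it is a limit of torus measures. Let $D$ be the transition kernel of
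simple random walk on $\bbZ^d$, with Fourier transform $\hat D$. Put
$G=\sum_{t\ge0}D^t$ and $J=2d\beta$.

\begin{lemma}\label{lem:GD}
Let $\mu$ be an ergodic state, $\alpha\in[q]$, and
$X_x=\one\{\sigma_x=\alpha\}$. For every finitely supported
$h:\bbZ^d\to\bbR$,
\[
\mu\Bigl(\exp\sum_xh_x\bigl(X_x-\mu(X_0)\bigr)\Bigr)\le
\exp\Bigl(\frac{\langle h,Gh\rangle}{2J}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $g$ be a finitely supported real function on edges. Put
$F=\sum_eg_e\nabla_eX$ and $M=e^{\|g\|^2/2\beta}$. For disjointly supported
translates $F_i$ and $t>0$, expanding the product and applying \eqref{GD} to
each term gives $\mu_L(\prod_{i\le N}(1+te^{F_i}))\le(1+tM)^N$. By
\eqref{transfer}, $\mu(\log(1+te^F))\le\log(1+tM)$. Letting $t\downarrow0$,
we get $\mu(e^F)\le M$.

Now let $P=(1+D)/2$, and take $g=\nabla\varphi$ with
$\varphi=\frac1{4d}\sum_{t<T}P^th$. Since $2d(1-D)\varphi=h-P^Th$ has sum
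zero,
\[
F=\sum_x(h-P^Th)_x\bigl(X_x-\mu(X_0)\bigr).
\]
Moreover, integrating over the dual torus with normalized measure,
\[
\|g\|^2=\int|\hat h|^2\,\frac{(1-\hat P^T)^2}{2d(1-\hat D)}
\le\frac{\langle h,Gh\rangle}{2d}.
\]
By ergodicity, the spectral measure of $X-\mu(X_0)$ has no atom at the
origin, and $0\le\hat P<1$ elsewhere. So the part of $F$ involving $P^Th$
tends to zero in $L^2(\mu)$ as $T\to\infty$. Fatou's lemma finishes the
proof.
\end{proof}

Let $Q$ be a cube with $\ell^d$ vertices. Since
$G(0,x)\le C(1+\|x\|)^{2-d}$, the function $h=\one_Q/|Q|$ has
$\langle h,Gh\rangle\le C\ell^{2-d}$. Thus, with $c_0=c_0(d)>0$, every
ergodic state satisfies
\begin{equation}\label{tail}
\mu\bigl(|m_Q-\rho(\mu)|>t\bigr)\le2q\exp\bigl(-c_0\beta t^2\ell^{d-2}\bigr).
\end{equation}

\begin{corollary}\label{cor:closed}
The sets $\cM(\beta)$ and $\Theta(\beta)$ are compact, and
$0\in\Theta(\beta_0)$.
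\end{corollary}

\begin{proof}
Let $\mu^{(i)}$ be ergodic states at $\beta_i\to\beta>0$, with
$\rho(\mu^{(i)})\to\rho$. Any limit point is a state at $\beta$. By
\eqref{tail}, under this state $m_Q\to\rho$ in probability as $Q$ grows. So
almost all of its ergodic components have color frequencies $\rho$, and
$\rho\in\cM(\beta)$. Taking $\beta_i=\beta$ gives compactness. Taking
$\beta_i\uparrow\beta_0$ and using Lemma~\ref{lem:star} gives
$0\in\Theta(\beta_0)$.
\end{proof}

\section{Key Ingredients for the Lower Bounds}\label{sec:key}

\subsection{Blocks and the Two Main Estimates}

Fix $d,q,\beta$. Call a set $U\subset\bbR^q$ \emph{admissible} if its
boundary has positive distance from $\cM$. Fix such a set, and choose
$\delta\in(0,1)$ with $\dist(\partial U,\cM)>3\delta$. A point within
$3\delta$ of $\rho\in\cM$ then belongs to $U$ if and only if $\rho$ does.

Let $k$ be a power of two, and let $n$ be the largest even integer with
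$nk\le L$. The \emph{blocks} of $T_{L,d}$ are the cubes
\[
B_z=kz+\{0,\dots,k\}^d,\qquad z\in\Gamma:=\{0,\dots,n-1\}^d .
\]
Blocks with neighboring indices share a face. Define
\[
W=\{z\in\Gamma:m_{B_z}\in U\},\qquad w=\frac{|W|}{n^d},\qquad v=k^{-d^2}.
\]
For $K\ge0$, let $\tilde\mu_L$ be the probability measure proportional to
$e^{-KL^{d-1}w}\mu_L$. In the next two lemmas, how large $k$ must be depends
only on $d,q,\beta,U$. In particular, it does not depend on $K$.

\begin{lemma}\label{lem:peierls}
If $k$ is large enough, then for every $K\ge0$ and all $L\ge L_0(k,K)$,
\[
\tilde\mu_L(v\le w\le1-v)\le\exp\bigl(-\tfrac13kvL^{d-1}\bigr).
\]
\end{lemma}

\begin{lemma}\label{lem:step}
Suppose that $U$ is invariant under permutations of the coordinates. If $k$
is large enough, there is $c>0$ such that a step $\sigma\to\sigma'$ of SW in
equilibrium satisfies
$\bbP(|w(\sigma)-w(\sigma')|>v)\le e^{-cL^d}$ for all large $L$.
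\end{lemma}

\subsection{Bad Blocks}

A block $B$ is \emph{good} if $\dist(m_B,\cM)\le\delta$ and
$|m_\Sigma-m_B|\le\delta$ for each of its $2d$ faces $\Sigma$. Otherwise it
is \emph{bad}. If two neighboring blocks are good, their frequency vectors
lie within $3\delta$ of the same point of $\cM$. So either both indices
belong to $W$ or neither does.

Let $\zeta$ be the probability that all $n^d$ blocks are bad under the
untilted measure $\mu_{nk}$ on the torus of side $nk$. The following variant
of the chessboard estimate \cite{FILS} allows for the tilt and for arbitrary
$L$. Its proof is in the appendix.

\begin{lemma}\label{lem:chess}
There is $C=C(d,q,\beta,k,K)$ such that, for large $L$ and every set $\cB$
of blocks,
\[
\tilde\mu_L(\text{all blocks in $\cB$ are bad})\le
e^{CL^{d-2}}\bigl(2\zeta^{1/n^d}\bigr)^{|\cB|}.
\]
\end{lemma}

\begin{lemma}\label{lem:allbad}
If $k$ is large enough, then $\zeta\le\exp(-k^{1/3}n^d)$ for all large $n$.
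\end{lemma}

\begin{proof}
In this proof $L=nk$. We start with a consequence of \eqref{GD}. Let
$\Delta_l=\sum_eg^l_e\nabla_es$ for $l=1,\dots,N$, with real coefficients.
Suppose that, for some integer $i\geq1$, all $|g_e^l|\le i^{1-d}$, each
$\Delta_l$ involves at most $d(2i)^d$ edges, and each edge is involved in at
most $2^d$ of the $\Delta_l$. Then, with $c_1=\beta/(2d4^d)$,
\begin{equation}\label{diff}
\mu_L\Bigl(\frac1N\sum_l|\Delta_l|>i^{-1/4}\Bigr)\le
\bigl(2qe^{-c_1\sqrt i}\bigr)^N .
\end{equation}
Indeed, $\sum_l|\Delta_l|$ is the maximum of $\sum_l y_l\cdot\Delta_l$ over
the $(2q)^N$ choices of $y_l\in\{\pm u_1,\dots,\pm u_q\}$. For each choice,
the field $g_e=\sum_lg^l_ey_l$ has $\|g\|^2\le d4^dNi^{2-d}$. By \eqref{GD}
and Markov's inequality, the sum exceeds $Ni^{-1/4}$ with probability at
most $\exp(-c_1Ni^{d-5/2})$. Since $d\ge3$, this proves \eqref{diff}.

For a power of two $i\le k$, call the cubes $iz+\{0,\dots,i-1\}^d$ the
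$i$-cubes. For $i<k$, let $\hat Q$ be the $2i$-cube containing the $i$-cube
$Q$. We apply \eqref{diff} to two families.

The first consists of the differences $m_Q-m_{\hat Q}$ over all $i$-cubes
$Q$. If $Q'=Q+i\hat e$ for a unit lattice vector $\hat e$, then
\[
m_{Q'}-m_Q=i^{-d}\sum_{x\in Q}(s_{x+i\hat e}-s_x)
\]
telescopes over edges parallel to $\hat e$, with coefficients at most
$i^{1-d}$. Any two $i$-cubes in $\hat Q$ are joined by at most one such step
in each direction. Averaging over $Q'\subset\hat Q$ expresses
$m_Q-m_{\hat Q}$ through the edges of $\hat Q$, in the required form.

The second family consists of the differences $m_\Sigma-m_B$ over all blocks
$B$ and their faces $\Sigma$. Telescoping along the edges of $B$ normal to
$\Sigma$ gives the required form with $i=k$.

Now fix a power of two $j$ so large that $7j^{-1/4}\le\delta/5$, that
$2q\le e^{c_1\sqrt j/2}$, and that
\begin{equation}\label{choicej}
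2q\exp\bigl(-c_0\beta(\delta/10)^2j^{d-2}\bigr)<\frac\delta{10}\,j^{-d}.
\end{equation}
For $k>j$, consider the following events.
\begin{itemize}
\item[(a)] At most a fraction $\delta/10$ of the $j$-cubes $Q$ have
$\dist(m_Q,\cM)>\delta/10$.
\item[(b)] For each power of two $i\in[j,k/2]$, the average of
$|m_Q-m_{\hat Q}|$ over the $i$-cubes is at most $i^{-1/4}$.
\item[(c)] The average of $|m_\Sigma-m_B|$ over blocks and their faces is at
most $k^{-1/4}$.
\end{itemize}

For large $L$, event (a) fails with probability at most $e^{-c_2L^d}$, where
$c_2>0$ does not depend on $k$. Otherwise we could condition on its failure
along a sequence of tori and apply Lemma~\ref{lem:transfer}(ii). This would
give a state in which a fixed $j$-cube has $\dist(m_Q,\cM)>\delta/10$ with
probability at least $\frac\delta{10}j^{-d}$. By the ergodic decomposition,
that contradicts \eqref{tail} and \eqref{choicej}.

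There are $(k/i)^dn^d$ cubes of side $i$, and $\sqrt i\,(k/i)^d\ge\sqrt k$.
So by \eqref{diff}, each condition in (b) and (c) fails with probability at
most $\exp(-c_1\sqrt k\,n^d/2)$. For large $k$, all three events therefore
hold with probability at least $1-\exp(-k^{1/3}n^d)$.

Suppose that they hold. The vector $m_B$ is within $d/k$ of the frequency
vector of the $k$-cube contained in $B$. Compare the latter with the
$j$-cubes inside it through the intermediate scales, and use that
$\sum i^{-1/4}\le7j^{-1/4}$ over the powers of two $i\ge j$. This shows that
the average over blocks of $\dist(m_B,\cM)+\sum_\Sigma|m_\Sigma-m_B|$ is at
most
\[
\frac\delta5+7j^{-1/4}+\frac dk+2dk^{-1/4}<\delta
\]
for large $k$. Hence some block is good.
\end{proof}

\subsection{Contours: Proof of Lemma~\ref{lem:peierls}}

Regard $\Gamma$ as a grid graph without periodic identifications, and let
$\partial W$ be the edge boundary of $W$ in $\Gamma$. Every edge of
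$\partial W$ has a bad endpoint. Choosing one endpoint of each edge of a set
$F$ produces at least $|F|/2d$ distinct blocks. By Lemmas~\ref{lem:chess}
and \ref{lem:allbad},
\begin{equation}\label{edges}
\tilde\mu_L(F\subset\partial W)\le e^{CL^{d-2}}\eta^{|F|},\qquad
\eta=2\bigl(2e^{-k^{1/3}}\bigr)^{1/2d}.
\end{equation}
Note that $\eta$ decays faster than any power of $k$.

Call two edges of $\Gamma$ linked if they lie in a common unit square. The
components of $\partial W$ under this relation are its \emph{contours}. An
edge is linked to fewer than $6d$ others, so it lies in at most $(6de)^r$
connected sets of $r$ edges.

A unit square contains an even number of edges of $\partial W$, all in the
same contour. The unit squares generate the cycle space of $\Gamma$, so each
contour $\gamma$ meets every cycle in an even number of edges. Hence
$\gamma$ is the edge boundary of a set $\Int\gamma$, which we choose with
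$|\Int\gamma|\le n^d/2$. The edge-isoperimetric inequality in the grid
\cite{BL} states that $|\partial A|\ge|A|^{1-1/d}$ whenever $|A|\le n^d/2$.
Thus $|\Int\gamma|\le|\gamma|^{d/(d-1)}$. The symmetric difference of the
sets $\Int\gamma$ has boundary $\partial W$, so it is $W$ or its complement.
With $V=vn^d$, we conclude that
\[
v\le w\le1-v\quad\Longrightarrow\quad\sum_\gamma|\gamma|^{d/(d-1)}\ge V
\quad\Longrightarrow\quad\sum_\gamma b(\gamma)\ge V^{1-1/d},
\]
where $b(\gamma)=V^{-1/d}\min\{|\gamma|^{d/(d-1)},V\}$.

We have $b(\gamma)\le|\gamma|$ and $b(\gamma)\le V^{-1/d}|\gamma|^2$. Expand
the product over contours of $1+(e^{b(\gamma)}-1)$. Distinct contours are
disjoint, so \eqref{edges} applies to each term and gives
\[
\tilde\mu_L\bigl(e^{\sum_\gamma b(\gamma)}\bigr)\le e^{CL^{d-2}}
\exp\Bigl(V^{-1/d}\,dn^d\sum_{r\ge1}r^2(6de^2\eta)^r\Bigr)
\le e^{CL^{d-2}}\exp\bigl(\tfrac12V^{1-1/d}\bigr).
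\]
The last step holds once $k$ is so large that
$d\sum_rr^2(6de^2\eta)^r\le v/2$. Finally,
$V^{1-1/d}=kv(nk)^{d-1}$ by the choice of $v$, and $nk/L\to1$. Markov's
inequality proves the lemma.\qed

\subsection{One Step of SW: Proof of Lemma~\ref{lem:step}}

Suppose that the event has probability $e^{-o(L^d)}$ along a sequence of
tori. Condition the triple $(\sigma,\omega,\sigma')$ on it, average over
translations, and take a local limit point $\Pi$. On the event, at least
$vn^d$ blocks have exactly one of $m_B(\sigma)$ and $m_B(\sigma')$ in $U$.
Therefore
\begin{equation}\label{mismatch}
\Pi\bigl(\text{exactly one of $m_{B_0}(\sigma)$, $m_{B_0}(\sigma')$ is in
$U$}\bigr)\ge vk^{-d}.
\end{equation}

By Lemma~\ref{lem:transfer}(ii), the $\Pi$-laws of $(\sigma,\omega)$ and
$(\sigma',\omega)$ are $\pi_\mu$ and $\pi_{\mu'}$ for some states
$\mu,\mu'$. By the ergodic decomposition and Lemma~\ref{lem:star}, the
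limiting color frequencies $\rho$ of $\sigma$ and $\rho'$ of $\sigma'$ exist
almost surely and lie in $\cM$. Both have the form \eqref{star} with the
same $\theta$, namely the density of vertices in infinite clusters of
$\omega$. By the symmetry of $U$, either both are in $U$ or neither is.

The event in \eqref{mismatch} thus requires
$|m_{B_0}(\sigma)-\rho|>\delta$ or $|m_{B_0}(\sigma')-\rho'|>\delta$. By
\eqref{tail}, its probability is at most
$4q\exp(-c_0\beta\delta^2k^{d-2})$. For large $k$ this is less than
$vk^{-d}$, a contradiction.\qed

\section{Lower Bounds on the Mixing Time}\label{sec:lower}

\subsection{A General Bottleneck}

\begin{theorem}\label{thm:general}
Let $d\ge3$, $q\ge2$ and $\beta>0$. Suppose that $U$ is admissible and that
$\cM(\beta)$ meets both $U$ and its complement. Then
$\tHB(T_{L,d})\ge e^{cL^{d-1}}$ for some $c>0$ and all large $L$. If $U$ is
also invariant under permutations of the coordinates, the same holds for
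$\tSW(T_{L,d})$.
\end{theorem}

\begin{proof}
Put $K=6d\beta+2$. Choose $k\ge6K+3$ large enough for the lemmas of
Section~\ref{sec:key} to apply to both $U$ and its complement, and for
$2q\exp(-c_0\beta\delta^2k^{d-2})\le v/4$ to hold. Passing to the complement
replaces $w$ by $1-w$. So for each $L$ we may assume that
$\mu_L(w<1/2)\le1/2$.

Take an ergodic state $\mu$ with $\rho(\mu)\notin U$, and view $w$ as a
function of the spins in $\{0,\dots,L-1\}^d$. At most a fraction $d/n$ of
the blocks wrap around the torus. Applying \eqref{tail} to the others, we
get $\mu(w)\le v/4+d/n\le v/2$ for large $L$. Thus $\mu(w<v)\ge1/2$, and
Lemma~\ref{lem:transfer}(i) gives
\begin{equation}\label{light}
\mu_L(w<v)\ge\tfrac12e^{-3d\beta L^{d-1}}.
\end{equation}
Since $1-2v\ge1/2$, it follows that
\[
\tilde\mu_L(w>1-v)\le\frac{e^{-K(1-v)L^{d-1}}}{e^{-KvL^{d-1}}\mu_L(w<v)}
\le2e^{-L^{d-1}}.
\]
With Lemma~\ref{lem:peierls}, this shows that $\tilde\mu_L(w<v)\ge1/2$ for
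large $L$. Removing the tilt and using Lemma~\ref{lem:peierls} again,
\begin{equation}\label{ratio}
\frac{\mu_L(v\le w\le2v)}{\mu_L(w<v)}\le
e^{2KvL^{d-1}}\,\frac{\tilde\mu_L(v\le w\le2v)}{\tilde\mu_L(w<v)}
\le2e^{(2K-k/3)vL^{d-1}}\le2e^{-vL^{d-1}}.
\end{equation}

Let $S=\{w\le2v\}$, so that $\mu_L(S)\le1/2$. For either chain,
\[
\bbP(\sigma\in S,\ \sigma'\notin S)\le\mu_L(v\le w\le2v)
+\bbP\bigl(|w(\sigma)-w(\sigma')|>v\bigr).
\]
For HB the last term vanishes when $L$ is large, since a vertex lies in at
most $2^d$ blocks. For SW with symmetric $U$ it is at most $e^{-cL^d}$, by
Lemma~\ref{lem:step}. In both cases \eqref{cond}, \eqref{light} and
\eqref{ratio} give $\tau\ge e^{vL^{d-1}}/12$ for large $L$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:HB}}

For $\alpha\in[q]$, let
\begin{equation}\label{Ualpha}
U_\alpha=\{m\in\bbR^q:m_\alpha>m_{\alpha'}\text{ for all }\alpha'\ne\alpha\}.
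\end{equation}
By Lemma~\ref{lem:star} and \eqref{theta0}, every point of $\cM$ has one
coordinate that exceeds all others by at least $\theta^0(\beta)>0$. So each
$U_\alpha$ is admissible. By the symmetry between colors, $\cM$ meets each
of these disjoint sets. Apply Theorem~\ref{thm:general} to $U_1$.\qed

\subsection{Proof of Theorem~\ref{thm:SW}}

By Corollary~\ref{cor:closed}, $\Theta(\beta_0)$ is a compact subset of
$[0,\theta^1(\beta_0)]$ containing both endpoints. By hypothesis it omits
some $t$ in between. The set
\[
U=\Bigl\{m\in\bbR^q:\max_\alpha m_\alpha>\frac{1+(q-1)t}q\Bigr\}
\]
is then admissible and symmetric, and $\cM$ meets both $U$ and its
complement. Apply Theorem~\ref{thm:general}.\qed

\section{The Transition in High Dimensions}\label{sec:highd}

As in \cite{BC}, we use Gaussian domination to compare the model with
mean-field theory. Here we apply it to one color at a time and in
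exponential form, which makes the error uniform in $q$.

\subsection{Monochromatic Thin Sets}

Call a nonempty finite set $A\subset\bbZ^d$ \emph{thin} if
$|A\cap(x+\Lambda_t)|\le d^2t$ for all $x\in\bbZ^d$ and all integers
$t\ge1$. Recall that $J=2d\beta$.

\begin{lemma}\label{lem:thin}
For every $\eps>0$ there is $d_1(\eps)$ such that, for $d\ge d_1(\eps)$, all
$q$ and $\beta$, every ergodic state $\mu$, every color $\alpha$ and every
thin set $A$,
\[
\mu(\sigma\equiv\alpha\text{ on }A)\le
\bigl(q^{-1}e^{J(\theta(\mu)+\eps)}\bigr)^{|A|}.
\]
\end{lemma}

\begin{proof}
Let $I_t=\langle\one_A,D^t\one_A\rangle/|A|$ and $I=\sum_{t\ge2}I_t$. We
first show that $I=O(d^{-1/2})$, with an absolute constant. Thinness gives
$I_t\le d^2t\max_xD^t(0,x)\le d^2t\int|\hat D|^t$. Therefore
\[
\sum_{t\ge8}I_t\le8d^2\int\frac{\hat D^8}{(1-|\hat D|)^2}
\le8d^2\Bigl(\int\hat D^{16}\Bigr)^{1/2}
\Bigl(2\int(1-\hat D)^{-4}\Bigr)^{1/2}.
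\]
The function $\hat D$ is an average of $d$ independent, bounded, symmetric
variables, so $\int\hat D^{16}=O(d^{-8})$. The last integral is finite for
$d=9$ and, by Jensen's inequality, no larger for $d>9$. Hence
$\sum_{t\ge8}I_t=O(d^{-2})$. Also, $I_t$ is the $t$-th moment of $\hat D$
under the probability density $|\hat\one_A|^2/|A|$. So $I_t\le I_8^{1/4}$
for $2\le t\le7$, which proves the claim.

Let $X_y=\one\{\sigma_y=\alpha\}$ and $h=J\one_{A^c}D\one_A$. Thus $h_y$ is
$\beta$ times the number of neighbors of $y\notin A$ in $A$. Let $e(A)$ be
the number of edges inside $A$. Given the spins outside $A$, the
configuration $\sigma\equiv\alpha$ on $A$ has weight
$\exp(\beta e(A)+\sum_yh_yX_y)$. The total weight is at least
$q^{|A|}\exp(\sum_yh_y/q)$, by dropping the edges inside $A$ and applying
Jensen's inequality. Hence
\[
\mu(\sigma\equiv\alpha\text{ on }A)\le q^{-|A|}e^{\beta e(A)}\,
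\mu\Bigl(\exp\sum_yh_y(X_y-1/q)\Bigr).
\]
We have $\mu(X_0)-1/q\le\theta(\mu)$ and $\sum_yh_y\le J|A|$. Since
$0\le h\le JD\one_A$, we have $\langle h,Gh\rangle\le J^2I|A|$. Moreover
$\beta e(A)=\frac12JI_1|A|\le\frac12J\sqrt I\,|A|$. By Lemma~\ref{lem:GD},
the right side is at most
$[q^{-1}\exp(J(\theta(\mu)+\frac12\sqrt I+\frac12I))]^{|A|}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:highd}}

Let $J_q=2\frac{q-1}{q-2}\log(q-1)$, the mean-field transition point. Put
$J_*=\frac{21}{20}J_q$ and $\beta_*=J_*/2d$. We have
$J_3/3=\frac43\log2<0.93$, and $J_q/q\le3\log(q-1)/q<0.84$ for $q\ge4$. Thus
$1\le J_*<0.98q$. We claim that there is an absolute $\eps>0$ such that, for
all $q\ge3$,
\begin{equation}\label{eps}
J_*e^{2\eps J_*}\le0.99q\qquad\text{and}\qquad
e^{2\eps J_*}-1<\frac{(q-2)^2}{21(q-1)}.
\end{equation}
Indeed, $J_*\le4.2\log q$, so $\eps=1/10$ works for all large $q$. A smaller
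$\eps$ also covers the finitely many other values. We take $d$ larger than
$d_1(\eps)$ and so large that $(75d^2)^d\,0.99^{d^2}<1$.

\medskip\noindent\emph{Step 1: if $\beta\le\beta_*$, then
$\Theta(\beta)\cap(0,\eps]=\emptyset$.}
We extract a thin set from the infinite cluster by a binary tree
construction, in the manner of \cite{Rath}. Let $\ell=d^2$ and
$r_j=5^j\ell$. A $0$-\emph{pattern} at $x$ is a self-avoiding path with
$\ell$ vertices starting at $x$. For $j\geq1$, a $j$-pattern at $x$ consists
of a $(j-1)$-pattern at $x$ and a $(j-1)$-pattern at a point $x'$ with
$\|x'-x\|_\infty=r_j$.

By induction, a $j$-pattern at $x$ lies within distance $\frac54r_j$ of $x$.
Its two halves are therefore at distance at least $r_j/2$ from each other,
and it consists of $2^j$ disjoint paths. A box $y+\Lambda_t$ can meet both
halves of an $i$-pattern only if $5^i\le4t/\ell\le t$. So such a box meets
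at most $t$ of the paths, and the vertex set of every pattern is thin. The
number $N_j$ of $j$-patterns at $0$ satisfies $N_0\le(2d)^{\ell-1}$ and
$N_j\le(3r_j)^dN_{j-1}^2$. This gives
\[
N_j\le\bigl[(2d)^{\ell-1}(75\ell)^d\bigr]^{2^j}.
\]

Let $\mu$ be an ergodic state with $\theta(\mu)\le\eps$. Every vertex of an
infinite cluster starts an infinite self-avoiding open path, which meets
every $\ell^\infty$ sphere around that vertex. So if $0\lra\infty$, then for
each $j$ the cluster of $0$ contains a $j$-pattern at $0$ whose paths are
open. Its $\ell2^j$ vertices all have the same color. Use
Lemmas~\ref{lem:star} and \ref{lem:thin}, the bound $2dp\le J\le J_*$, and
\eqref{eps}:
\[
\theta(\mu)\le qN_j\,p^{(\ell-1)2^j}\bigl(q^{-1}e^{2\eps J_*}\bigr)^{\ell2^j}
\le q\bigl[(75d^2)^d\,0.99^{d^2}\bigr]^{2^j}.
\]
Letting $j\to\infty$ shows that $\theta(\mu)=0$.

\medskip\noindent\emph{Step 2: $\beta_0<\beta_*$.}
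Suppose not. For $\beta<\beta_*$, every ergodic state then has $\theta=0$.
A pair of neighbors is thin, so by Lemma~\ref{lem:thin} an edge is
monochromatic with probability at most $q^{-1}e^{2\eps J_*}$ in every state.
This applies in particular to the limit points of $\mu_L$. Let
$f(\beta)=\lim_LL^{-d}\log Z_L$. Integrating the derivative of
$L^{-d}\log Z_L$ from $0$ to $\beta_*$ gives
\[
f(\beta_*)\le\log q+\frac{J_*}{2q}e^{2\eps J_*}.
\]
For a lower bound, apply the Gibbs variational inequality to the product
measure whose one-site law gives mass $\frac{q-1}q$ to one color and
$\frac1{q(q-1)}$ to each of the others. With
$\kappa=\frac{(q-2)^2}{q(q-1)}$, this law has entropy
$\log q-\frac12J_q\kappa$, and two independent samples agree with
probability $\frac1q+\kappa$. Thus
\[
f(\beta_*)\ge\log q+\frac{J_*}{2q}+\frac{J_*-J_q}2\,\kappa .
\]
Since $J_*-J_q=J_*/21$, the two bounds contradict \eqref{eps}.

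\medskip
By Step 1, $\theta^1(\beta)>\eps$ for $\beta_0<\beta\le\beta_*$. By Step 2
and right-continuity, $\theta^1(\beta_0)\ge\eps$. Step 1 at $\beta=\beta_0$
now gives both assertions of the theorem.\qed

\section{Slab Percolation}\label{sec:slab}

\begin{lemma}\label{lem:cut}
Let $\beta>\beta_0$. Let $\mathcal C$ be the event that no open path in
$T_{L,d}$ joins $H_1=\{|x_d|\le L/5\}$ to $H_2=\{|x_d-L/2|\le L/5\}$. Then
$\phi_L(\mathcal C)\le e^{-cL^{d-1}}$ for some $c>0$ and all large $L$.
\end{lemma}

\begin{proof}
Let $w_\alpha$ be the variable $w$ for the set $U_\alpha$ in \eqref{Ualpha},
with $k$ large and $K=0$. Call $\sigma$ \emph{ordered} if some
$w_\alpha>1-v$. If $\sigma$ is not ordered, then either some $w_\alpha$ lies
in $[v,1-v]$, or all $w_\alpha<v$. In the second case at least half of the
blocks are bad, since a good block has $m_B$ in some $U_\alpha$. By
Lemmas~\ref{lem:peierls}, \ref{lem:chess} and \ref{lem:allbad}, $\sigma$ is
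ordered with probability at least $1-e^{-cL^{d-1}}$.

Draw $(\sigma,\omega)$ from $\pi_L$. Obtain $\sigma'$ by applying a cyclic
permutation to the colors of all clusters that meet $H_1$. Then $\sigma'$
also has law $\mu_L$. On $\mathcal C$, the colors in $H_1$ are permuted and
those in $H_2$ are unchanged. Each $H_i$ contains at least a third of the
blocks, so $\sigma$ and $\sigma'$ cannot both be ordered. Hence
$\phi_L(\mathcal C)\le2e^{-cL^{d-1}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slab}]
Clearly $\hat p_c\ge p_c$. For $0<a<1/4$, let
$R=\{x\in\Lambda_N:|x_d|\le aN\}$, and let $\cD$ be the event that no open
path in $R$ joins its top to its bottom. Write $\psi_p$ for the free measure
on $\Lambda_{4N}$ with parameter $p$. By Severo's theorem
\cite[Theorem 1.3]{Sev}, we have $p\ge\hat p_c$ whenever
$\limsup_NN^{1-d}\log(1/\psi_p(\cD))>0$ for some $a$.

It thus suffices to refute the assumption that, for some $p_2\in(p_c,1)$ and
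every $a$, we have $\log\psi_{p_2}(\cD)=o(N^{d-1})$. Fix
$p_c<p_0<p_1<p_2$, let $L=8N+4$, and write $\phi_p$ for the random cluster
measure on $T_{L,d}$. Below, constants $C$ depend on neither $a$ nor $N$,
and $N$ is large depending on $a$.

Put $t=\log\frac p{1-p}$. On any graph, the $t$-derivative of the logarithm
of the Potts partition function is the expected number of open edges. The
free energies per edge of $T_{L,d}$ and of the free box $\Lambda_N$ differ
by $O(1/N)$. For an edge $e$ of $R$, comparison with translates of
$\Lambda_N$ shows that $\psi_p(\omega_e)$ is at least the mean edge density
of the free measure on $\Lambda_N$. Integrating over $p\in[p_1,p_2]$, we get
\[
\int\sum_{e\subset R}\bigl[\phi_p(\omega_e)-\psi_p(\omega_e)\bigr]\,dt
\le CaN^{d-1}.
\]
Next, $-\frac d{dt}\log\psi_p(\cD)
=\sum_e[\psi_p(\omega_e)-\psi_p(\omega_e\mid\cD)]$, and every term is
nonnegative by FKG. So our assumption gives
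\[
\int\sum_{e\subset R}\bigl[\psi_p(\omega_e)-\psi_p(\omega_e\mid\cD)\bigr]\,dt
=o(N^{d-1}).
\]
On $\Lambda_{4N}$, the measure $\phi_p$ dominates $\psi_p$, which dominates
$\psi_p(\cdot\mid\cD)$. For some $p\in[p_1,p_2]$, a monotone coupling of
$\phi_p$ and $\psi_p(\cdot\mid\cD)$ therefore has at most $CaN^{d-1}$
disagreements in $R$ on average. Hence, with $\phi_p$-probability at least
$1/2$, one can produce $\cD$ by closing at most $2CaN^{d-1}$ edges. By
monotonicity the same holds under $\phi_{p_1}$.

Now close each edge of a sample of $\phi_{p_1}$ independently with a small
probability $\chi=\chi(p_0,p_1,q)>0$. The result dominates $\phi_{p_0}$ by
Holley's criterion, because both $p$ and $p_-$ increase strictly with $p$.
Consequently
\[
\phi_{p_0}(\cD)\ge\tfrac12\chi^{2CaN^{d-1}}.
\]
Tile each of the two horizontal layers centered at heights $\pm L/4$ by
$4^{d-1}$ translates of $R$. Suppose that all the corresponding translates
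of $\cD$ occur, and that the $O(aN^{d-1})$ edges between different tiles are
closed. Then $\mathcal C$ occurs. By FKG,
$\phi_{p_0}(\mathcal C)\ge e^{-C'aN^{d-1}}$ with $C'$ independent of $a$.
For small $a$ this contradicts Lemma~\ref{lem:cut}.
\end{proof}

\appendix

\section{A Chessboard Estimate for Arbitrary Side Length}

We prove Lemma~\ref{lem:chess}. Here constants $C$ may depend on
$d,q,\beta,k,K$. Let $L'=nk$ and $r=L-L'<2k$, and let
$f=\lim_LL^{-d}\log Z_L$. For a rectangular torus with sides
$L_1,\dots,L_d$, volume $V$ and partition function $Z$, we have
\begin{equation}\label{free}
|\log Z-fV|\le\beta V\sum_{i=1}^d\frac1{L_i}.
\end{equation}
Indeed, both $\log Z$ and $fV$ exceed the logarithm of the free partition
function of the box by an amount between zero and the right side.

Consider tori with all $L_i\in\{L,L'\}$. Each contains the blocks $B_z$,
$z\in\Gamma$. Let $F=(F_z)_{z\in\Gamma}$ be a family of nonnegative
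functions of the spins in a block, each invariant under the $d$ reflections
$x_i\mapsto k-x_i$. Define
\[
Y_{L_1,\dots,L_d}(F)=e^{-fV}\sum_\sigma e^{\beta|E(\sigma)|}
\prod_{z\in\Gamma}F_z(\sigma|_{B_z}).
\]
We write $Y_L$ and $Y_{L'}$ for the two cubic tori, and $Y[H]$ when all
$F_z$ equal the same function $H$. From now on
$H=\exp(-KL^{d-1}n^{-d}\one\{m_B\in U\})$, so that the product of $H$ over
the blocks is the tilt $e^{-KL^{d-1}w}$. We claim that
\begin{align}
Y_L(F)&\le e^{CL^{d-2}}\prod_{z\in\Gamma}Y_{L'}[F_z]^{1/n^d},\label{upper}\\
Y_L[H]&\ge e^{-CL^{d-2}}\,Y_{L'}[H].\label{lowerY}
\end{align}

We change the sides from $L$ to $L'$ one at a time, and describe the step in
the first direction. Let $V'\le L^{d-1}$ be the volume of the cross-section.
For spin configurations $\xi,\xi'$ on the cross-section, put
\[
\sT(\xi,\xi')=e^{-fV'}\exp\Bigl(\frac\beta2|E(\xi)|
+\beta\sum_x\one\{\xi_x=\xi'_x\}+\frac\beta2|E(\xi')|\Bigr).
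\]
This matrix is positive semidefinite, since the $q\times q$ matrix
$1+(e^\beta-1)\one\{\alpha=\alpha'\}$ is. Letting $L_1\to\infty$ in
\eqref{free} shows that $\|\sT\|\le e^{CL^{d-2}}$. For $0\le j<n$, let
\[
\sA_j(\xi^0,\xi^k)=\sum_{\xi^1,\dots,\xi^{k-1}}\
\prod_{i=1}^k\sT(\xi^{i-1},\xi^i)\prod_{z:\,z_1=j}F_z ,
\]
where the $F_z$ are evaluated on the layers $\xi^0,\dots,\xi^k$. By
reflection invariance, $\sA_j$ is symmetric. As $n$ is even, H\"older's
inequality for traces gives
\[
Y_{L,L_2,\dots,L_d}(F)=\Tr(\sA_0\cdots\sA_{n-1}\sT^r)
\le\|\sT\|^r\prod_{j=0}^{n-1}\bigl(\Tr\sA_j^n\bigr)^{1/n}.
\]
Here $\Tr\sA_j^n$ is $Y_{L',L_2,\dots,L_d}$ of the family obtained by
repeating the $j$-th layer of $F$. Iterating over the $d$ directions proves
\eqref{upper}.

For \eqref{lowerY}, all the $\sA_j$ equal a single matrix $\sA$, and
$0\le\sA\le\sT^k$ entrywise because $H\le1$. Both $\sA^n$ and $\sT$ are
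positive semidefinite. Hence
\[
\|\sT\|^{2k-r}\Tr(\sA^n\sT^r)\ge\Tr(\sA^n\sT^{2k})\ge\Tr\sA^{n+2}
\ge\Tr\sA^n\cdot\bigl(q^{-V'}\Tr\sA^n\bigr)^{2/n}.
\]
The first inequality compares operators, the second compares entries, and
the third is the power mean inequality for the $q^{V'}$ eigenvalues of
$\sA$. The tilt is at least $e^{-KL^{d-1}}$, so
$\Tr\sA^n\ge e^{-CL^{d-1}}$ by \eqref{free}. Since $n$ is of order $L$, the
last factor is at least $e^{-CL^{d-2}}$. Thus
$Y_{L,L_2,\dots,L_d}[H]\ge e^{-CL^{d-2}}Y_{L',L_2,\dots,L_d}[H]$, and
iteration proves \eqref{lowerY}.

Finally, take $F_z=H\one_{\rm bad}$ for the blocks in $\cB$, and $F_z=H$ for
the others. By \eqref{upper} and \eqref{lowerY},
\[
\tilde\mu_L(\text{all blocks in $\cB$ are bad})=\frac{Y_L(F)}{Y_L[H]}
\le e^{CL^{d-2}}
\Bigl(\frac{Y_{L'}[H\one_{\rm bad}]}{Y_{L'}[H]}\Bigr)^{|\cB|/n^d}.
\]
The last ratio is at most $e^{KL^{d-1}}\zeta$, and
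$e^{KL^{d-1}/n^d}\le2$ for large $L$. This proves the lemma.\qed

\end{document}
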